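\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Stable recovery of a Riemannian metric]{H\"older stable recovery of a Riemannian metric from wave data under geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stability of Gel'fand's inverse problem, in which a Riemannian metric is sought from waves generated and recorded on part of a manifold. The known H\"older estimates rest on the geodesic ray transform and restrict conjugate points. We prove H\"older stability with no such restriction. It holds for an open and dense set of the metrics that satisfy the geometric control condition, and for the Dirichlet-to-Neumann map of \emph{every} non-trapping surface with strictly convex boundary. For interior data near a given metric, finitely many sources suffice.

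The argument has two steps. First we pair the linearized wave with adjoint solutions steered from the observation region. This gives a semi-Fredholm system, and exact controllability shows that its kernel consists of changes of coordinates. Then we use the local uniformity of the linear estimate to treat the nonlinear problem.
\end{abstract}

\maketitle

\section{Introduction}

The wave equation on a Riemannian manifold is the basic model for imaging an anisotropic medium, in seismology as well as in medical ultrasound. The mathematical theory is presented in \cite{KKL}. Let $M$ be a closed manifold with an unknown metric $g$, and let $\omega\subset M$ be an accessible open set. A source $F$ supported in $(0,T)\times\omega$ generates the wave $u=u_g^F$ given by
\begin{equation}\label{wave}
(\partial_t^2-\Delta_g)u=F,\qquad u=0\quad\text{for } t\le0 .
\end{equation}
The measurements are modeled by the operator $\Lambda_g^TF=u|_{(0,T)\times\omega}$. Gel'fand's inverse problem asks for $g$, up to a change of coordinates. In its original form the manifold has a boundary and the data are the Dirichlet-to-Neumann map. We treat both forms.

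Uniqueness holds in complete generality, by the boundary control method of Belishev--Kurylev \cite{BK} and the unique continuation theorem of Tataru \cite{Tat}. Stability is much less understood. For general geometries, Anderson et al.\ \cite{AKKLT} proved continuity of the inverse map. Bosi--Kurylev--Lassas \cite{BKL} and Burago--Ivanov--Lassas--Lu \cite{BILL} obtained iterated logarithmic rates. The recent preprint \cite{OAI} gives uniqueness from zero-frequency data in dimension at least three, but problems at one frequency are exponentially unstable \cite{Man}.

H\"older estimates were proved by Stefanov--Uhlmann near the Euclidean metric and for generic simple metrics \cite{SU98,SU05}; see also \cite{BD,Mon}. For a conformal factor, Bao--Zhang \cite{BZ} allow certain fold caustics, and Stefanov--Uhlmann--Vasy \cite{SUV} use a convex foliation in dimension at least three. These works use transmitted waves and rely on a stable geodesic ray transform. On a surface that transform is unstable as soon as there are conjugate points \cite{MSU}.

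The waves themselves are stably observable under a much weaker hypothesis, the geometric control condition of Bardos--Lebeau--Rauch \cite{BLR}. Is the \emph{metric} then H\"older stable as well? Liu--Oksanen \cite{LO} showed that observability gives Lipschitz stability for the low frequencies of an isotropic wave speed. To our knowledge the question has otherwise remained open, even for non-trapping surfaces. We answer it affirmatively for all such surfaces with strictly convex boundary. In every dimension we answer it under an explicit additional condition, which holds on an open and dense set of metrics. Our local estimate for interior data uses finitely many sources. Data of that size were used in \cite{RS} to recover a potential and in \cite{ORS} to recognize the flat metric.

The strategy comes from Acosta's work on radiative transport \cite{Aco}, which has relatives for waves in \cite{PY,Aco2}. There the difference of two solutions is paired with controlled adjoint solutions. The unknown depends on neither time nor direction, so the pairing yields an invertible operator plus a compact one. The resulting estimate is locally uniform and passes to the nonlinear problem. We make two changes. In place of velocity averaging, compactness comes from the separation of two waves with different velocities. In place of the analytic Fredholm theorem, we determine the kernel by a second use of controllability.

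Several other ingredients are borrowed. The ellipticity of reflection data, and the artifacts caused by rays that meet twice, are well known in seismic imaging \cite{Bey,Rak,KSV,Sto}. The kernel computation is a linearized boundary control argument, of a kind also used in \cite{OYY}. The interpolation in the nonlinear step follows \cite{SU09}. The results are stated in Section \ref{S2} and proved in Section \ref{S3}.

\section{Background and statement of main results}\label{S2}

Throughout, $M$ is closed and connected, of dimension $n\ge2$. Metrics, tensors and vector fields are real, and they are smooth unless stated otherwise. Sources may be complex. Norms and geodesics refer to a reference metric $g_0$, and geodesics have unit speed. We identify vectors with covectors and write $SM$ for the unit sphere bundle.

\begin{definition}[Direct Problem]
Given $g$, $F$ and a symmetric $2$-tensor $h$, find the solution $u$ of (\ref{wave}) and its derivative $\dot u=\dot u^F_{g,h}$ with respect to $g$ in the direction $h$. The latter vanishes for $t\le0$ and solves
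\begin{equation}\label{lin}
(\partial_t^2-\Delta_g)\dot u=\dot\Delta_hu:=-\dv(h\nabla u)+\tfrac12\la\nabla\tr h,\nabla u\ra .
\end{equation}
\end{definition}

Fix a compactly supported $F\in H^3$. For $g$ and $g+h$ near $g_0$ in $C^4$, energy estimates on $(0,T)\times M$ give
\begin{equation}\label{taylor}
\|\dot u^F_{g,h}\|_{L^2}\le C\|h\|_{C^3},\qquad
\|u^F_{g+h}-u^F_g-\dot u^F_{g,h}\|_{L^2}\le C\|h\|_{C^3}^2 .
\end{equation}
Let $K_gZ=\mathcal L_Zg$ be the Killing operator. Put $K=K_{g_0}$ and let $K^*$ be its formal adjoint. A diffeomorphism that fixes an open set pointwise does not change the data on that set. Likewise, $h=K_gZ$ has zero linearized data on any open set where $Z=0$.

\subsection{Tools from control theory}

Put $t_0=T/2$ and $WF=u^F_{g_0}(t_0)$. Let $U\subset M$ be open and nonempty.

\begin{theorem}[\cite{BLR}]\label{exact}
Suppose that every geodesic meets $U$ at some time in $(-t_0,t_0)$. Then $W:L^2((0,t_0)\times U)\to H^1(M)$ has a bounded right inverse $\mathcal C$.
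\end{theorem}

This is the dual of the observability inequality on $(0,T)\times U$, applied to solutions that are odd about $t_0$. We call $\mathcal C$ the \emph{control operator}.

\begin{theorem}[\cite{Tat,KKL}]\label{approx}
Let $0<\tau\le t_0$. Every smooth function supported in $\{d(\cdot,U)<\tau\}$ is a limit in $C^\infty(M)$ of functions $WF$ with $F\in C_c^\infty((t_0-\tau,t_0)\times U)$.
\end{theorem}

This is usually stated in $L^2$. The same Hahn--Banach argument gives the $C^\infty$ version, because unique continuation extends to distributional waves by mollification in time.

\begin{theorem}[\cite{BK,HLOS}]\label{unique}
If $g=g'$ on $\omega$ and $\Lambda^T_g=\Lambda^T_{g'}$ for all $T$, then $g=\phi^*g'$ for a diffeomorphism $\phi$ equal to the identity on $\omega$.
\end{theorem}

\subsection{Reflections and admissible metrics}

A \emph{reflection} at $(x,\xi)\in SM$ consists of geodesics $\alpha,\beta$ and times $0<t_1<t_*<t_2<T$ such that
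\[
\alpha(t_1)\in\omega,\qquad \alpha(t_*)=\beta(t_*)=x,\qquad \beta(t_2)\in\omega,
\]
and $\dot\beta(t_*)-\dot\alpha(t_*)$ is a nonzero multiple of $\xi$. So a signal leaves $\omega$, bounces off the hyperplane $\xi^\perp$, and returns to $\omega$.

If $\alpha(t)=\beta(t)$ at another time $t\in[t_1,t_2]$, we call the two unit vectors parallel to $\dot\beta(t)-\dot\alpha(t)$ \emph{ghosts} of the reflection. There are finitely many. Set $V_0=\emptyset$, and let $V_{i+1}$ consist of the points of $SM$ at which some reflection has all its ghosts in $V_i$. These sets increase and are invariant under $\xi\mapsto-\xi$. They are open, since the ghosts of nearby reflections lie near the ghosts of the original one.

\begin{definition}
The metric $g_0$ is \emph{admissible} for $(\omega,T)$ if
\begin{itemize}
\item[(i)] every geodesic meets $\omega$ at some time in $(-T/2,T/2)$, and
\item[(ii)] $\bigcup_iV_i=SM$.
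\end{itemize}
\end{definition}

Condition (i) is geometric control. It provides a \emph{backscattering} reflection at every $(x,\xi)$, with $t_*=T/2$, $t_1=T-t_2$, $\dot\beta(t_*)=\pm\xi$ and $\alpha(t)=\beta(T-t)$. Thus (ii) concerns only the ghosts.

\begin{proposition}\label{geom}
\textup{(a)} The metrics with $V_1=SM$ form a $C^2$-open set. This set is $C^\infty$-dense among the metrics that have a reflection at every point of $SM$, and in particular among those satisfying \textup{(i)}.

\textup{(b)} If a smooth function has positive definite Hessian on $M\setminus\omega$, then $g_0$ is admissible for all large $T$.
\end{proposition}

\subsection{Main results for the inverse problem}

Let $g_0$ be admissible. By compactness, (i) and (ii) still hold with $\omega$ replaced by any sufficiently large open set $\omega_0\Subset\omega$. Fix such a set and put $Q=(0,T)\times\omega_0$. Fix a smoothly bounded open set $D$ with $\omega_0\Subset D\Subset\omega$, each component of which meets $\omega_0$. Fix $0\le\chi\in C_c^\infty(D)$ equal to one near $\overline{\omega}_0$.

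Define $\mathcal E_g=K^*K_g+\chi$. The operator $\mathcal E_{g_0}$ is elliptic and self-adjoint. It is positive definite, because a Killing field that vanishes on an open set is zero. Hence $\mathcal E_g$ is invertible for $g$ near $g_0$. Taking $Z=\mathcal E_g^{-1}K^*h$, we obtain a unique splitting
\begin{equation}\label{split}
h=f+K_gZ,\qquad K^*f=\chi Z .
\end{equation}

\begin{definition}[Linear Inverse Problem]
Let $h$ vanish on $D$. Given $\dot u^F_{g,h}|_Q$ for some sources $F$, find $f$ and $Z|_D$.
\end{definition}

\begin{definition}[Nonlinear Inverse Problem]
Let $g_1=g_2$ on $\omega$. Estimate $\psi^*g_2-g_1$, for some diffeomorphism $\psi$, by the difference of the measurements.
\end{definition}

\begin{theorem}[Main Result 1]\label{main1}
Let $g_0$ be admissible. There exist sources $F_1,\dots,F_L\in H^3$ with compact support in $Q$, positive integers $s,k$, and constants $\eps,C>0$ with the following property. If $\|g-g_0\|_{C^k}<\eps$ and $h=0$ on $D$, then the splitting \textup{(\ref{split})} satisfies
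\begin{equation}\label{linest}
\|f\|_{H^{-s}(M)}+\|Z\|_{H^{-s}(D)}\le C\sum_{l=1}^L\|\dot u^{F_l}_{g,h}\|_{L^2(Q)} .
\end{equation}
\end{theorem}

This estimate loses derivatives relative to (\ref{taylor}), so the inverse function theorem does not apply. Its uniformity in $g$, together with a priori smoothness, is nevertheless enough for the nonlinear problem.

\begin{theorem}[Main Result 2]\label{main2}
Fix an integer $m\ge0$ and $0<\mu<1$.

\textup{(a)} Let $g_0$ and $F_1,\dots,F_L$ be as in Theorem \ref{main1}. There exist $k,\eps,C$ such that, if $\|g_i-g_0\|_{C^k}<\eps$ for $i=1,2$ and $g_1=g_2$ on $\omega$, then
\begin{equation}\label{nonlinest}
\|\psi^*g_2-g_1\|_{C^m}\le C\Big(\sum_{l=1}^L\|u^{F_l}_{g_1}-u^{F_l}_{g_2}\|_{L^2(Q)}\Big)^{\mu}
\end{equation}
for a diffeomorphism $\psi$ equal to the identity on $\omega_0$.

\textup{(b)} Let $\mathcal G_0\subset\mathcal G$ be $C^\infty$-compact sets of metrics that all agree on $\omega$, and let every metric in $\mathcal G_0$ be admissible. There exist $T'$ and $C$ such that, for all $g_1\in\mathcal G_0$ and $g_2\in\mathcal G$, some diffeomorphism $\psi$ satisfies
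\[
\|\psi^*g_2-g_1\|_{C^m}\le C\|\Lambda^{T'}_{g_1}-\Lambda^{T'}_{g_2}\|_{L^2\to L^2}^{\mu}.
\]
\end{theorem}

In (b) the two metrics need not be close, and $g_2$ is subject to no geometric hypothesis.

Next let $N$ be a compact connected manifold with boundary. Let $\mathcal N_g:H^1\to L^2$ be the Dirichlet-to-Neumann map of the wave equation on $(0,T)\times\partial N$, with zero initial data.

\begin{corollary}\label{bdry}
Let $(N,g_0)$ be non-trapping with strictly convex boundary. Assume one of the following:
\begin{itemize}
\item[(1)] $\dim N=2$;
\item[(2)] $N$ carries a strictly convex function;
\item[(3)] $(N,g_0)$ is simple;
\item[(4)] $g_0$ lies in a certain open and dense subset of the non-trapping metrics with strictly convex boundary.
\end{itemize}
Then, for $T$ large and every $m$, there exist $k$ and $\eps,\mu,C>0$ such that $\|g_i-g_0\|_{C^k}<\eps$, $i=1,2$, implies
\[
\|\psi^*g_2-g_1\|_{C^m(N)}\le C\|\mathcal N_{g_1}-\mathcal N_{g_2}\|^\mu
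\]
for a diffeomorphism $\psi$ fixing $\partial N$ pointwise.
\end{corollary}

The method also applies in some situations with trapped rays.

\begin{corollary}\label{neg}
Let $\omega$ be any nonempty open set, however small. For $g_0$ in an open and dense subset of the negatively curved metrics on $M$, the conclusions of Theorems \ref{main1} and \ref{main2}\textup{(a)} hold for $T$ large.
\end{corollary}

Physically, a fine inhomogeneity can be almost invisible to transmitted waves, because its effect is cancelled at a conjugate point. It still produces an echo. Geometric control brings the echo back to the sensors, and condition (ii) allows the echoes to be assigned to their origins one layer at a time.

We do not know whether (i) implies (ii) for large $T$, or whether (ii) can be dropped. In particular, we do not obtain Corollary \ref{bdry} for every non-trapping metric in dimension three and higher. Our constants come from compactness and are not explicit.

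\section{Proof of the main results}\label{S3}

We first prove Theorem \ref{main1} from two lemmas, which are established afterwards. Lemma \ref{compact} gives the semi-Fredholm property and Lemma \ref{kernel} identifies the kernel.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $s$ and the finitely many sources of Lemma \ref{compact}. Continue this list by a sequence in $C_c^\infty(Q)$ that is dense in $L^2(Q)$. If the theorem fails, there are $g_j\to g_0$ in $C^\infty$ and tensors $h_j=f_j+K_{g_j}Z_j$, vanishing on $D$, such that
\begin{equation}\label{normal}
\|f_j\|_{H^{-s}}+\|Z_j\|_{H^{-s}(D)}=1,\qquad
\sum_{l\le j}\|\dot u^{F_l}_{g_j,h_j}\|_{L^2(Q)}\le \frac1j .
\end{equation}
They satisfy
\begin{equation}\label{gauge}
K^*f_j=\chi Z_j\ \text{ on }M,\qquad K_{g_j}Z_j=-f_j\ \text{ on }D .
\end{equation}
The tensor $\eta_j=f_j+K_{g_j}(\chi Z_j)$ vanishes on $\omega_0$. It has the same data on $Q$ as $h_j$, since $(1-\chi)Z_j=0$ near $\overline\omega_0$.

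We use Korn's inequality in the form
\[
\|Z\|_{H^{1-s}(D)}\le C\big(\|K_{g_j}Z\|_{H^{-s}(D)}+\|Z\|_{H^{-s}(D)}\big).
\]
To obtain it, recall that $\nabla^2Z$ is a linear combination of $\nabla K_{g_j}Z$ and curvature times $Z$. Then apply twice Ne\v cas' inequality $\|w\|_{H^r(D)}\le C(\|\nabla w\|_{H^{r-1}(D)}+\|w\|_{H^{r-1}(D)})$, valid for all integers $r$ \cite{AG}.

Along a subsequence, therefore, $Z_j\to Z$ in $H^{-s}(D)$. By Lemma \ref{compact} with $\eps_j=1/j$, we may also assume that $f_j\to f$ in $H^{-s}$ with $f$ smooth. The limits satisfy (\ref{gauge}) for $g_0$. Since $K$ has injective symbol, $Z$ is smooth in $D$.

Put $\eta=f+K(\chi Z)$. For smooth $F$ we can pass to the limit in (\ref{lin}) in the sense of distributions. By density, $\dot u^F_{g_0,\eta}=0$ on $Q$ for all $F\in C_c^\infty(Q)$. Lemma \ref{kernel} gives $\eta=KY$ with $Y=0$ on $\omega_0$.

Hence $f=KY'$ with $Y'=Y-\chi Z$. On $D$ the field $Y'+Z$ is Killing and vanishes on $\omega_0$, so it vanishes on $D$. Consequently $\mathcal E_{g_0}Y'=K^*f-\chi Z=0$. Thus $Y'=0$, $f=0$ and $Z|_D=0$, which contradicts (\ref{normal}).
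\end{proof}

In the next lemma a sequence of distributions is called \emph{bounded} if it is bounded in some Sobolev space, of any order. A covector lies outside the \emph{wave front set of the sequence} if some pseudodifferential operator elliptic there maps the sequence to a bounded subset of $C^\infty$. The standard results on products, propagation of singularities, geometrical optics and elliptic parametrices \cite{Hor} hold for such sequences when $g_j\to g_0$ in $C^\infty$. Indeed, each underlying estimate involves only finitely many derivatives of the metric.

\begin{lemma}\label{compact}
Assume \textup{(ii)} for $\omega_0$. There exist a positive integer $s$ and finitely many sources $F_l\in H^3$, compactly supported in $Q$, with the following property. Suppose that $g_j\to g_0$ in $C^\infty$, that $f_j$ and $Z_j|_D$ are bounded and satisfy \textup{(\ref{gauge})}, and that $\eta_j=f_j+K_{g_j}(\chi Z_j)$ satisfies
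\[
\|\dot u^{F_l}_{g_j,\eta_j}\|_{L^2(Q)}\le\eps_j\quad\text{for all }l,\qquad 0<\eps_j\le1 .
\]
Then $f_j=\eps_jf_j'+f_j''$, with $f_j'$ bounded in $H^{-s}$ and $f_j''$ bounded in $C^\infty$.
\end{lemma}

\begin{proof}
Call a sequence \emph{$s$-controlled} on an open conic set if it has the form $\eps_jw_j'+w_j''$, where $w_j'$ is bounded in $H^{-s}$, and $w_j''$ is bounded and has no wave front in that set. We prove the following claim by induction on $i$.

\emph{Each point of $V_i$ has a conic neighborhood, a finite set of sources and a number $s$, all independent of the sequences, such that $f_j$ is $s$-controlled on that neighborhood.}

The lemma then follows from the compactness of $SM$ and a microlocal partition of unity. The case $i=0$ is empty. Assume the claim for $i$, and let $(x_0,\xi)\in V_{i+1}$. We may always discard finitely many $j$.

\emph{Step 1: the gauge term.} A left parametrix of $K_{g_j}$ in $D$ and (\ref{gauge}) give $\chi Z_j=G_jf_j$ modulo a sequence bounded in $C^\infty$. Here the $G_j$ form a bounded family of classical pseudodifferential operators of order $-1$. Modulo such sequences,
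\begin{equation}\label{G}
\eta_j=(I+K_{g_j}G_j)f_j,\qquad (K^*-G_j)f_j=0 .
\end{equation}
In particular $\eta_j$ is controlled wherever $f_j$ is.

\emph{Step 2: the illumination and the adjoint solutions.} Take a reflection at $(x_0,\xi)$ whose ghosts lie in $V_i$. Put $\theta_1=\dot\alpha(t_*)$ and $\theta_2=\dot\beta(t_*)$. Since $f_j$ is real, we may change the sign of $\xi$ and assume
\begin{equation}\label{e}
\theta_1=e-\sqrt{1-|e|^2}\,\xi,\qquad\theta_2=e+\sqrt{1-|e|^2}\,\xi,\qquad e\perp\xi,\quad|e|<1 .
\end{equation}
Increasing $t_1$ slightly, we may assume that $\alpha(t_1)$ is not conjugate to $\alpha(t_*)$ along $\alpha$.

Let $F$ be conormal to the point $(t_1,\alpha(t_1))$ and supported close to it. We take its symbol classical, elliptic at the null covector $(-1,\dot\alpha(t_1))$, supported in a narrow cone about that covector, and of order so low that $F\in H^3$. The wave front set of $u_j=u^F_{g_j}$ then lies in a narrow conic neighborhood of
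\[
\{(t,\alpha(t);-1,\dot\alpha(t)):t_1\le t\le T\}.
\]
In a small neighborhood $\mathcal O$ of $(t_*,x_0)$ we have, modulo a sequence bounded in $C^\infty$,
\begin{equation}\label{u}
u_j(t,x)=\int_0^\infty e^{i\sigma(\phi_j(x)-t)}p_j(x,\sigma)\,d\sigma .
\end{equation}
Here $\phi_j(x)-t_1$ is the length of the $g_j$-geodesic near $\alpha$ from $\alpha(t_1)$ to $x$, so $d\phi_j(x_0)\to\theta_1$. The $p_j$ are classical symbols, uniformly elliptic at $x_0$.

Let $\zeta$ range over a narrow cone about $\theta_2$, and put $\lambda=|\zeta|_{g_j(x_0)}\ge1$. Choose a smooth local solution of the eikonal equation, homogeneous of degree one in $\zeta$, with
\[
|d_xS_j(x,\zeta)|_{g_j}=\lambda,\qquad S_j(x_0,\zeta)=0,\qquad d_xS_j(x_0,\zeta)=\zeta .
\]
Geometrical optics gives exact solutions $v=v_{j,\zeta}$ of $(\partial_t^2-\Delta_{g_j})v=0$ such that, for $t$ near $t_*$,
\begin{equation}\label{v}
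v=e^{-i(S_j(x,\zeta)-\lambda t)}q_j(t,x,\zeta)+O(\lambda^{-\infty}).
\end{equation}
The $q_j$ are classical symbols of order zero, and $q_j(t_*,\cdot,\zeta)$ is a fixed cutoff equal to one at $x_0$. Up to $O(\lambda^{-\infty})$, the family $v$ is microlocalized on $[0,T]$ in a narrow conic neighborhood of $\{(t,\beta(t);1,-\dot\beta(t))\}$.

Put $\Phi_j=S_j-\lambda\phi_j$. At $(x_0,\theta_2)$ the mixed Hessian of $\Phi_j$ tends to $I-\theta_1\otimes\theta_2$, whose determinant is $1-\la\theta_1,\theta_2\ra>0$. We take $\mathcal O$ so small that this Hessian stays close to its value at that point.

\emph{Step 3: the duality pairing.} Let $\kappa_0\in C_c^\infty(\mathcal O)$ equal one near $(t_*,x_0)$. Let $\kappa(t)$ drop from one to zero in a short interval just before $t_2$, during which $\beta(t)\in\omega_0$. We may assume that $\kappa=1$ on $\mathcal O$. Pairing (\ref{lin}) with $\kappa v$ gives
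\begin{equation}\label{pair}
\int\kappa v\,\dot\Delta_{\eta_j}u_j=\int\dot u^F_{g_j,\eta_j}\,[\partial_t^2,\kappa]v=O(\eps_j\lambda)+O(\lambda^{-\infty}).
\end{equation}
Here we use that $[\partial_t^2,\kappa]v$ is $O(\lambda^{-\infty})$ in $C^\infty$ outside a compact subset of $Q$. We also use that $\dot u^F_{g_j,\eta_j}$ is bounded. This holds because the time frequency is nonzero on the wave front set of $u_j$, while $\eta_j$ is independent of time. The same observation shows that $\eta\mapsto\dot\Delta_\eta u_j$ is uniformly bounded from $H^{-s}$ to $H^{-s'}$, with $s'$ depending only on $s$ and $F$.

By the induction hypothesis and Step 1, $\eta_j=\eps_j\eta_j'+\eta_j''$. Here $\eta_j'$ is bounded in a fixed space $H^{-s}$, and $\eta_j''$ has no wave front in a fixed neighborhood of the ghosts. The term $\eps_j\eta_j'$ contributes $O(\eps_j\lambda^{s'})$ to $\int(\kappa-\kappa_0)v\,\dot\Delta_{\eta_j}u_j$.

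For $\eta_j''$ we use the product rule for wave front sets. A contribution that is not $O(\lambda^{-\infty})$ requires a ray $\alpha'$ of $u_j$ and a ray $\beta'$ of $v$ that meet at the same time, in the support of $\kappa-\kappa_0$. It also requires $\dot\beta'-\dot\alpha'$ to be zero or in the wave front set of $\eta_j''$. Now shrink the two cones and the supports of $F$ and $q_j(t_*,\cdot,\zeta)$. By compactness, at every such meeting $\dot\beta'-\dot\alpha'$ is nonzero and lies in the fixed neighborhood of the ghosts. So $\eta_j''$ contributes $O(\lambda^{-\infty})$. These choices do not depend on the sequences. Taking $s'\ge1$, we conclude from (\ref{pair}) that
\begin{equation}\label{E}
E_j(\zeta):=\int\kappa_0v\,\dot\Delta_{\eta_j}u_j
\quad\text{satisfies}\quad
|E_j(\zeta)|\le C\eps_j\lambda^{s'}+C_r\lambda^{-r}\ \text{ for all }r .
\end{equation}

\emph{Step 4: the principal part.} Integration by parts gives
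\[
E_j=\int\eta_j(\nabla u_j,\nabla(\kappa_0v))-\tfrac12(\tr\eta_j)\dv(\kappa_0v\nabla u_j).
\]
Insert (\ref{u}) and (\ref{v}), and apply stationary phase in $(t,\sigma)$. The critical point is $t=\phi_j(x)$, $\sigma=\lambda$. We obtain
\[
E_j(\zeta)=\int e^{-i\Phi_j(x,\zeta)}\la a_j(x,\zeta),\eta_j(x)\ra\,dx+O(\lambda^{-\infty})
\]
with classical symbols $a_j$. At $(x_0,\theta_2)$ the principal part of $a_j$ tends to a nonzero multiple of the linear form
\begin{equation}\label{symbol}
\ell_e(\eta)=\eta(\theta_1,\theta_2)+\tfrac12\big(1-\la\theta_1,\theta_2\ra\big)\tr\eta
=\eta(e,e)+(1-|e|^2)\tr(\eta|_{\xi^\perp}).
\end{equation}

Truncate $E_j$ at modulus $C\eps_j\lambda^{s'}$. By (\ref{E}), this writes it as $\eps_jO(\lambda^{s'})$ plus a uniformly rapidly decreasing function. Multiply by $e^{i\Phi_j(y,\zeta)}\lambda^{-s'-n-1}$ and by a conic cutoff near $(x_0,\theta_2)$, and integrate in $\zeta$. The result is $\eps_j$ times a sequence bounded in $L^\infty$, plus a sequence bounded in $C^\infty$.

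Since the mixed Hessian is nondegenerate, the phase $\Phi_j(y,\zeta)-\Phi_j(x,\zeta)$ defines a pseudodifferential operator. We have thus found classical operators $P_j$, of fixed order, such that $P_j\eta_j$ is $0$-controlled everywhere. Their principal symbols at $(x_0,\xi)$ tend to a nonzero multiple of $\ell_e$.

\emph{Step 5: the elliptic system.} Every vector close to $e$ in $\xi^\perp$ defines through (\ref{e}) a reflection with ghosts in $V_i$. Suppose that $\ell_e(\eta)=0$ for an open set of $e$. The right side of (\ref{symbol}) is a polynomial in $e$. Its constant term gives $\tr(\eta|_{\xi^\perp})=0$, and then its quadratic term gives $\eta|_{\xi^\perp}=0$. By linear algebra, finitely many $e$ suffice for this conclusion. We carry out Steps 2--4 for each of them.

Consider the system formed by the resulting operators $P_j(I+K_{g_j}G_j)$ and by $K^*-G_j$. By (\ref{G}) it maps $f_j$ to a controlled sequence. The symbol of $K$ at $\xi$ takes values in tensors whose restriction to $\xi^\perp$ is zero. A tensor $f$ annihilated by the limiting principal symbols therefore satisfies $f|_{\xi^\perp}=0$ and $f(\xi,\cdot)=0$, so $f=0$.

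After normalizing the order of each row, the system has a microlocal left parametrix near $(x_0,\xi)$, uniformly for large $j$. The neighborhood and the orders depend only on $g_0$ and on the choices above. Hence $f_j$ is controlled there, which completes the induction.
\end{proof}

\begin{lemma}\label{kernel}
Assume \textup{(i)} for $\omega_0$. Let $\eta$ be smooth and vanish on $\omega_0$. If $\dot u^F_{g_0,\eta}=0$ on $Q$ for all $F\in C_c^\infty(Q)$, then $\eta=KY$ for a smooth field $Y$ vanishing on $\omega_0$.
\end{lemma}

\begin{proof}
Let $F,F'\in C_c^\infty((0,t_0)\times\omega_0)$ be real. Put $g_\rho=g_0+\rho\eta$ and
\[
w_\rho(t,t')=\int_Mu^F_{g_\rho}(t)\,u^{F'}_{g_\rho}(t')\,dV_{g_\rho}.
\]
This function vanishes for $t\le0$ and satisfies Blagoveshchenskii's identity
\[
(\partial_t^2-\partial_{t'}^2)w_\rho=\int_{\omega_0}\big(F(t)u^{F'}_{g_\rho}(t')-u^F_{g_\rho}(t)F'(t')\big)\,dV_{g_0}.
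\]
The $\rho$-derivative of the right side at $\rho=0$ vanishes for $t,t'\in(0,T)$. By d'Alembert's formula, so does that of $w_\rho(t_0,t_0)$. With $\dot WF=\dot u^F_{g_0,\eta}(t_0)+\frac14(\tr\eta)WF$, this reads
\begin{equation}\label{skew}
\la\dot WF,WF'\ra+\la WF,\dot WF'\ra=0 .
\end{equation}

By energy estimates, $W:L^2\to H^1$ and $\dot W:L^2\to L^2$ are bounded, so (\ref{skew}) extends to $L^2$ sources. Using the control operator, define the bounded map
\[
A=\dot W\mathcal C:H^1(M)\to L^2(M).
\]
Since $W$ is onto, (\ref{skew}) shows that $WF=0$ implies $\dot WF=0$. Thus $\dot W=AW$, and $A$ is skew-symmetric.

We show that $A$ is local. Let $x\ne y$. By (i), the open set $\{p\in\omega_0:d(p,y)<t_0\}$ is nonempty. It contains a point with $d(p,x)\ne d(p,y)$. Otherwise the two distances and their gradients would agree at some $p\ne x,y$ off both cut loci, and this forces $x=y$.

Interchanging $x$ and $y$ if necessary, we find $\tau\le t_0$ and a small ball $U\subset\omega_0$ with $d(y,U)<\tau<d(x,U)$. Let $\varphi$ be smooth and supported near $y$, and approximate it by functions $WF$ as in Theorem \ref{approx}. By finite speed of propagation, $AWF=\dot WF$ vanishes on $\{d(\cdot,U)>\tau\}$. Hence so does $A\varphi$. The Schwartz kernel of $A$ therefore vanishes near $(x,y)$, and by skew-symmetry also near $(y,x)$.

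It follows that $A$ is locally a differential operator with distributional coefficients \cite[Theorem 5.2.3]{Hor}. Testing the bound $H^1\to L^2$ on $e^{i\lambda x\cdot\xi}\varphi$ shows that its order is at most one. Write $B=A-\frac14\tr\eta=Y+b$, with a vector field $Y$ and a scalar $b$. Then
\[
\dot u^F_{g_0,\eta}(t_0)=BWF .
\]
By Theorem \ref{approx}, the functions $WF$ with $F\in C_c^\infty((0,t_0)\times\omega_0)$ are dense in $C^\infty(M)$. In particular their $1$-jets span at every point. Their images under $B$ are smooth and vanish on $\omega_0$. So $Y$ and $b$ are smooth and vanish on $\omega_0$.

Finally, replace $F$ by $\partial_t^2F$ and use (\ref{wave}) and (\ref{lin}) at time $t_0$. This gives $\dot\Delta_\eta=B\Delta_{g_0}-\Delta_{g_0}B$. Comparing the second order terms yields $\eta=\mathcal L_Yg_0$.
\end{proof}

We turn to the nonlinear problem.

\begin{proof}[Proof of Theorem \ref{main2}]
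(a) Suppose the assertion fails with $k=C=j$ and $\eps=1/j$ for every $j$. This gives sequences $g_1,g_2\to g_0$ in $C^\infty$, whose index we omit. We reach a contradiction by proving (\ref{nonlinest}) along their tails with a fixed constant.

For a small vector field $X$ let $\psi_X(x)=\exp_xX(x)$. Consider the equation
\begin{equation}\label{slice}
K^*f_*+\chi X=0,\qquad f_*=\psi_X^*g_2-g_1 .
\end{equation}
Its linearization in $X$ at $X=0$, $g_1=g_2=g_0$, is the isomorphism $\mathcal E_{g_0}:C^{r+2,1/2}\to C^{r,1/2}$. Apply the implicit function theorem for each $r$. With local uniqueness and elliptic regularity, we obtain smooth solutions with $X\to0$ and $f_*\to0$ in $C^\infty$.

Put $a=\|f_*\|_{H^{-s}}+\|X\|_{H^{-s}(D)}$, so that $a\to0$. Let $\tilde X$ be the extension of $X|_D$ to $M$ by an operator that is bounded in every $C^r$. Interpolation with the uniform $C^\infty$ bounds gives
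\begin{equation}\label{interp}
\|f_*\|_{C^r}+\|\tilde X\|_{C^r}\le C_{r,\nu}\,a^\nu\qquad\text{for all } r\text{ and }0<\nu<1 .
\end{equation}
In particular, expressions quadratic in $(f_*,\tilde X)$ are $O(a^{3/2})$ in every $C^r$.

Define $h=\psi_X^*g_2-\psi_{\tilde X}^*g_1$. It vanishes on $D$, since $\psi_X=\psi_{\tilde X}$ there and $\psi_X(D)\subset\omega$. By Taylor expansion and (\ref{slice}),
\[
h=f_*-K_{g_1}\tilde X+O(a^{3/2}),\qquad K^*h=-\mathcal E_{g_1}\tilde X+O(a^{3/2}).
\]
The splitting (\ref{split}) of $h$ with respect to $g_1$ therefore satisfies $Z=-\tilde X+O(a^{3/2})$ in $H^1$ and $f=f_*+O(a^{3/2})$ in $L^2$.

The diffeomorphism $\psi=\psi_X\circ\psi_{\tilde X}^{-1}$ is the identity on $\psi_X(D)\supset\overline\omega_0$. So $\psi^*g_2$ and $g_2$ have the same data on $Q$. Moreover
\[
\psi^*g_2-g_1=(\psi_{\tilde X}^{-1})^*h=h+O(a^{3/2}).
\]
Let $\delta$ be the sum in (\ref{nonlinest}). By (\ref{taylor}), $\|\dot u^{F_l}_{g_1,h}\|_{L^2(Q)}\le\delta+Ca^{3/2}$. Theorem \ref{main1} now gives $a\le C(\delta+a^{3/2})$, and hence $a\le C\delta$. Estimate (\ref{nonlinest}) follows from (\ref{interp}).

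(b) Suppose the assertion fails with $T'=C=j$ for every $j$. Along a subsequence, the offending metrics converge in $C^\infty$ to some $g_0\in\mathcal G_0$ and $g'\in\mathcal G$. Since $\|g_2-g_1\|_{C^m}$ is bounded, $\|\Lambda^j_{g_1}-\Lambda^j_{g_2}\|\to0$. Thus $g_0$ and $g'$ have the same data for all times. Theorem \ref{unique} gives $g_0=\phi^*g'$ with $\phi$ equal to the identity on $\omega$. Part (a), applied to $g_1$ and $\phi^*g_2$, yields a contradiction.
\end{proof}

It remains to verify the geometric statements.

\begin{proof}[Proof of Proposition \ref{geom}]
(a) A reflection without ghosts persists under small changes of the point of $SM$ and of the metric in $C^2$. Openness follows by compactness.

For density, consider the metrics $e^{2\varphi}g_0$, with $\varphi$ in a small ball $\mathcal B\subset C^k(M)$ and $k\ge4$ arbitrary. We identify their unit spheres by scaling. Cover $SM$ by finitely many small open sets $\mathcal W$. On each, use (\ref{e}) to choose $6n$ reflections $(\alpha_i,\beta_i)$ whose velocities at $x$ depend smoothly on $(x,\xi)$. We arrange that these velocities and their negatives are all distinct, and that they define reflections for every $\varphi\in\mathcal B$.

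Suppose that for some $(\varphi,x,\xi)$ all $6n$ reflections have ghosts. For each $i$, follow $\alpha_i$ and $\beta_i$ from time $t_*$ towards the time of a ghost. Stop at the first time $\tau_i\neq t_*$ at which one of them returns to $x$ or the two meet. In the first case keep only the loop. Otherwise keep both arcs. Accordingly one of the equations
\begin{equation}\label{bad}
\alpha_i(\tau_i)=x,\qquad\beta_i(\tau_i)=x,\qquad\alpha_i(\tau_i)=\beta_i(\tau_i)
\end{equation}
holds.

No retained arc has $x$ in its interior. So no arc overlaps itself along a segment. Two arcs can share a segment only if they traverse the same loop at $x$ from opposite ends. The two arcs of one index share no segment, since we stopped at their first meeting. Each index therefore conflicts with at most two others, and we can select $2n$ indices whose arcs cross in only finitely many points.

For these indices, (\ref{bad}) is a system of $2n^2$ equations. We claim that it is a submersion in $(\varphi,\tau_i)$ at the given point. On one arc of index $i$, choose an interior point that is not a crossing and is not conjugate to the endpoint. Vary $\varphi$ near that point by a function $\dot\varphi$ that vanishes on the arc. The other arcs do not move. This arc moves by the solution of $J''+RJ=\nabla\dot\varphi$ with zero initial data, where $R$ is the curvature operator along the arc. The normal gradient of $\dot\varphi$ can be prescribed, so all normal displacements of the endpoint occur. Varying $\tau_i$ supplies the remaining direction, because $\la\dot\beta_i-\dot\alpha_i,\dot\beta_i\ra>0$ at a meeting. This proves the claim.

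Every $\varphi\in\mathcal B$ with $V_1\ne SM$ thus lies in the projection of one of finitely many $C^1$ submanifolds of codimension $2n^2$ in the spaces $\mathcal B\times\mathcal W\times\mathbb R^{2n}$. These projections are Fredholm of index $4n-1-2n^2<0$. Their images are meagre by the Sard--Smale theorem. So there are arbitrarily small $\varphi$ with $V_1=SM$, and by openness they can be taken smooth.

(b) Let $\varrho$ be the given function. Along a geodesic in $M\setminus\omega$ its second derivative has a positive lower bound. Such geodesics therefore have bounded length, and (i) holds for large $T$.

Vectors based in $\omega$ lie in $V_1$, as one sees by taking $t_2-t_1$ small. Suppose that the compact set $SM\setminus\bigcup_iV_i$ is nonempty, and let $(x,\xi)$ maximize $\varrho(x)$ on it. Choose the sign of $\xi$ so that $d\varrho(\xi)\ge0$. Take the backscattering reflection with $\dot\beta(t_*)=\xi$ and with $t_2$ just after the first entry of $\beta$ into $\omega$. Then $\varrho(\beta(t))>\varrho(x)$ for $t_*<t\le t_2$. All ghosts are based at these points, so they lie in some $V_i$. Hence $(x,\xi)\in V_{i+1}$, a contradiction.
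\end{proof}

\begin{proof}[Proof of Corollary \ref{bdry}]
Extend $g_0$ to a collar with metric $dr^2+\gamma_r$, where $\partial_r\gamma_r>0$ for $0\le r\le T+1$. Then close up the manifold by doubling. Call the result $M$ and put $\omega=M\setminus N$. A geodesic that leaves $N$ has increasing $r$ for at least time $T$, and (i) holds for large $T$.

In case (2) the extension is admissible by Proposition \ref{geom}(b). Case (1) reduces to (2), since a non-trapping surface with strictly convex boundary carries a strictly convex function \cite{BGL}. In case (3), take backscattering reflections ending just outside $N$. A ghost would give a geodesic loop in a slightly larger simple manifold, so $V_1=SM$. In case (4) we take the metrics that have some extension satisfying (i) and $V_1=SM$ for some $T$. They form an open and dense set by Proposition \ref{geom}(a).

Let $q$ be the index $k$ of Theorem \ref{main2}(a) for the norm $C^{m+3}$ and the exponent $1/2$. We may assume that $\delta=\|\mathcal N_{g_1}-\mathcal N_{g_2}\|$ is small. After a change of coordinates fixing $\partial N$, both metrics have the same boundary normal coordinates $(x',x_n)$. We use the known stability at the boundary \cite{SU98,Mon,SY}: if $k$ is large, there is $\nu>0$ such that all derivatives of $g_1-g_2$ of order at most $q$ are $O(\delta^\nu)$ on $\partial N$. We may take $\nu\le1$.

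Put $\rho=\delta^{\nu/(q+1)}$ and $g_2'=g_2+\kappa(x_n/\rho)(g_1-g_2)$, where the cutoff $\kappa$ equals one near zero. If $\delta=0$, all boundary jets agree and we put $g_2'=g_2$. Taylor's formula gives $\|g_2'-g_2\|_{C^q}\le C\rho$. Extend $g_1$ to $M$, close to $g_0$, and extend $g_2'$ by $g_1$ on $\omega$.

Let $u=u^{F_l}_{g_1}$. Its trace on $(0,T)\times\partial N$ is bounded in $H^2$. The energy and normal derivative estimates for the Dirichlet problem \cite{KKL} give
\[
\|(\mathcal N_{g_1}-\mathcal N_{g_2'})u|_{\partial N}\|_{L^2}\le C(\delta+\rho)\le C\rho .
\]
Replace $u$ inside $N$ by the $g_2'$-wave with the same Dirichlet data. The new function solves (\ref{wave}) for $g_2'$, up to a single layer on $\partial N$ of size $O(\rho)$ in $L^2_tH^{-1}_x$. Hence $\|u^{F_l}_{g_1}-u^{F_l}_{g_2'}\|_{L^2(Q)}\le C\rho$. Theorem \ref{main2}(a) gives $\|\psi^*g_2'-g_1\|_{C^{m+3}}\le C\rho^{1/2}$, with $\psi$ equal to the identity on $\omega_0$.

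We may choose $\omega_0$ so that $\overline\omega\setminus\omega_0$ is a thin collar. It is swept out by the $g_1$-geodesics normal to a parallel hypersurface in $\omega_0$. The map $\psi$ sends the $\psi^*g_2'$-geodesics with the same initial data to these curves. By continuous dependence for the geodesic equation, $\psi^{-1}|_{\overline\omega}$ is $O(\rho^{1/2})$-close to the identity in $C^{m+1}$. Extend it to a diffeomorphism $\phi$ of $M$ with the same bound. Then $\psi\circ\phi$ fixes $\overline\omega$ pointwise, and its restriction to $N$ gives the estimate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{neg}]
In negative curvature the geodesic flow has a dense forward orbit. This property depends only on the endpoint at infinity of a lift, and the fundamental group acts minimally on the sphere at infinity. At each $x$, therefore, the directions whose forward geodesics meet $\omega$ form an open and dense set. Given $\xi$, this set meets its image under the map $\theta_2\mapsto-\theta_1$ defined by (\ref{e}). So for large $T$ there is a reflection at every point of $SM$. By Proposition \ref{geom}(a), condition (ii) holds for some $T$ on an open and dense set of negatively curved metrics.

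Condition (i) was used only in Lemma \ref{kernel}. Repeat the proof of Theorem \ref{main1} with $T=j$ at stage $j$, and with a dense family of sources in $(0,\infty)\times\omega_0$. It then suffices to prove the conclusion of Lemma \ref{kernel} when the linearized data vanish for all times.

For a source as in Step 2 above, $\dot u$ is a Lagrangian distribution away from the source, of order one higher than $u$. By the transport equation, its principal symbol along a ray $\gamma$ is a nonzero multiple of $\int\eta(\dot\gamma,\dot\gamma)\,dt$, taken from the source. This integral therefore vanishes on every geodesic segment with both ends in $\omega_0$.

Let $\gamma_0$ be a closed geodesic, and fix $p\in\omega_0$ and an element of $\pi_1(M,p)$ representing $\gamma_0$. The geodesic loop at $p$ in the $r$-th power of this class approaches $\gamma_0$ exponentially away from its ends. Hence $0=r\int_{\gamma_0}\eta+O(1)$ as $r\to\infty$, and $\int_{\gamma_0}\eta=0$. By Croke--Sharafutdinov \cite{CS}, a smooth symmetric $2$-tensor with zero integral over every closed geodesic has the form $KY$ with $Y$ smooth. Thus $\eta=KY$.

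It follows that $\la Y,\dot\gamma\ra$ takes the same value at all visits of a geodesic $\gamma$ to $\omega_0$. Using a dense orbit, we see that $\la Y(x),\theta\ra$ is constant on the unit vectors over $\omega_0$. It is odd in $\theta$, so $Y=0$ on $\omega_0$. This gives the conclusion of Theorem \ref{main1}, and the proof of Theorem \ref{main2}(a) applies unchanged.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aco} S. Acosta, Recovery of the absorption coefficient in radiative transport from a single measurement, \emph{Inverse Probl. Imaging} 9 (2015).

\bibitem{Aco2} S. Acosta, A control approach to recover the wave speed (conformal factor) from one measurement, \emph{Inverse Probl. Imaging} 9 (2015).

\bibitem{AG} C. Amrouche and V. Girault, Decomposition of vector spaces and application to the Stokes problem in arbitrary dimension, \emph{Czechoslovak Math. J.} 44 (1994).

\bibitem{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas and M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, \emph{Invent. Math.} 158 (2004).

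\bibitem{BZ} G. Bao and H. Zhang, Sensitivity analysis of an inverse problem for the wave equation with caustics, \emph{J. Amer. Math. Soc.} 27 (2014).

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem{BK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), \emph{Comm. Partial Differential Equations} 17 (1992).

\bibitem{BD} M. Bellassoued and D. Dos Santos Ferreira, Stability estimates for the anisotropic wave equation from the Dirichlet-to-Neumann map, \emph{Inverse Probl. Imaging} 5 (2011).

\bibitem{BGL} S. Betel\'u, R. Gulliver and W. Littman, Boundary control of PDEs via curvature flows: the view from the boundary, II, \emph{Appl. Math. Optim.} 46 (2002).

\bibitem{Bey} G. Beylkin, Imaging of discontinuities in the inverse scattering problem by inversion of a causal generalized Radon transform, \emph{J. Math. Phys.} 26 (1985).

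\bibitem{BKL} R. Bosi, Y. Kurylev and M. Lassas, Reconstruction and stability in Gelfand's inverse interior spectral problem, \emph{Anal. PDE} 15 (2022).

\bibitem{BILL} D. Burago, S. Ivanov, M. Lassas and J. Lu, Quantitative stability of Gel'fand's inverse boundary problem, \emph{Anal. PDE} 18 (2025).

\bibitem{CS} C. Croke and V. Sharafutdinov, Spectral rigidity of a compact negatively curved manifold, \emph{Topology} 37 (1998).

\bibitem{HLOS} T. Helin, M. Lassas, L. Oksanen and T. Saksala, Correlation based passive imaging with a white noise source, \emph{J. Math. Pures Appl.} 116 (2018).

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I--IV}, Springer, 1983--1985.

\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{KSV} A. ten Kroode, D.-J. Smit and A. Verdel, A microlocal analysis of migration, \emph{Wave Motion} 28 (1998).

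\bibitem{LO} S. Liu and L. Oksanen, A Lipschitz stable reconstruction formula for the inverse problem for the wave equation, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{Man} N. Mandache, Exponential instability in an inverse problem for the Schr\"odinger equation, \emph{Inverse Problems} 17 (2001).

\bibitem{MSU} F. Monard, P. Stefanov and G. Uhlmann, The geodesic ray transform on Riemannian surfaces with conjugate points, \emph{Comm. Math. Phys.} 337 (2015).

\bibitem{Mon} C. Montalto, Stable determination of a simple metric, a covector field and a potential from the hyperbolic Dirichlet-to-Neumann map, \emph{Comm. Partial Differential Equations} 39 (2014).

\bibitem{ORS} L. Oksanen, Rakesh and M. Salo, Rigidity in the Lorentzian Calder\'on problem with formally determined data, preprint, 2024.

\bibitem{OYY} L. Oksanen, T. Yang and Y. Yang, Linearized boundary control method for an acoustic inverse boundary value problem, \emph{Inverse Problems} 38 (2022).

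\bibitem{OAI} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, github.com/openai/math, 2026.

\bibitem{PY} J.-P. Puel and M. Yamamoto, Generic well-posedness in a multidimensional hyperbolic inverse problem, \emph{J. Inverse Ill-Posed Probl.} 5 (1997).

\bibitem{Rak} Rakesh, A linearised inverse problem for the wave equation, \emph{Comm. Partial Differential Equations} 13 (1988).

\bibitem{RS} Rakesh and M. Salo, The fixed angle scattering problem and wave equation inverse problems with two measurements, \emph{Inverse Problems} 36 (2020).

\bibitem{SU98} P. Stefanov and G. Uhlmann, Stability estimates for the hyperbolic Dirichlet to Neumann map in anisotropic media, \emph{J. Funct. Anal.} 154 (1998).

\bibitem{SU05} P. Stefanov and G. Uhlmann, Stable determination of generic simple metrics from the hyperbolic Dirichlet-to-Neumann map, \emph{Int. Math. Res. Not.} (2005).

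\bibitem{SU09} P. Stefanov and G. Uhlmann, Linearizing non-linear inverse problems and an application to inverse backscattering, \emph{J. Funct. Anal.} 256 (2009).

\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, On the stable recovery of a metric from the hyperbolic DN map with incomplete data, \emph{Inverse Probl. Imaging} 10 (2016).

\bibitem{SY} P. Stefanov and Y. Yang, The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds, \emph{Anal. PDE} 11 (2018).

\bibitem{Sto} C. Stolk, Microlocal analysis of a seismic linearized inverse problem, \emph{Wave Motion} 32 (2000).

\bibitem{Tat} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, \emph{Comm. Partial Differential Equations} 20 (1995).

\end{thebibliography}

\end{document}
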